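# Stable discrete series packets for all p-adic reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the discrete series of any connected reductive p-adic group is partitioned into finite packets, each supporting exactly one stable character up to scalars, with the formal degrees as coefficients. The packets of inner forms correspond bijectively, with matching stable characters on elliptic elements. There is no restriction on the group, the depth or p. Along the way we prove that the compactly supported cohomology of every local shtuka space vanishes below the middle degree.

## 1. Introduction

Let $F/\mathbb Q_p$ be finite, with uniformizer $\varpi$ and residue field $\mathbb F_q$, and let $G/F$ be connected reductive. Let $\mathrm{Disc}(G)$ be the set of irreducible unitary representations of $G(F)$ that are square-integrable modulo the centre. Write $\Theta_\pi$ for the character of $\pi$ and $d(\pi)$ for its formal degree. "Elliptic" means elliptic and strongly regular.

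Mœglin [Mo] studied the level zero discrete series of $SO(2n+1)$. For large $p$, and assuming a conjecture on pseudo-coefficients, she proved three things:

- the sum over a packet is stable;
- no other combination of its members is stable, up to scalars;
- these sums correspond between the two inner forms.

Such statements are expected for every group (cf. [Ka22, Conj. 2.2]). We prove them.

**Theorem A.** *There is a unique partition of $\mathrm{Disc}(G)$ into finite sets $\Pi$ such that the virtual characters*
$$S_\Pi=\sum_{\pi\in\Pi}d(\pi)\,\Theta_\pi$$
*form a basis of the space of stable linear combinations of discrete series characters. For $\pi\in\Pi$, the average of $\Theta_\pi$ over the conjugacy classes in an elliptic stable class is the value of $d(\pi)S_\Pi/\|S_\Pi\|^2$, where $\|S_\Pi\|^2=\sum_{\sigma\in\Pi}d(\sigma)^2$.*

**Theorem B** (Jacquet–Langlands correspondence). *Let $G'$ be an inner twist of $G$, and let $\epsilon$ denote the Kottwitz sign. There is a unique bijection $\Pi\leftrightarrow\Pi'$ between packets such that*
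$$\epsilon(G)\,S_\Pi(g)/\|S_\Pi\|=\epsilon(G')\,S_{\Pi'}(g')/\|S_{\Pi'}\|$$
*for all stably conjugate elliptic $g\in G(F)$ and $g'\in G'(F)$.*

**Theorem C.** *For every local shtuka datum $(G,b,\mu)$, level $K$ and prime $\ell\ne p$, the geometric cohomology $H^i_c(\mathrm{Sht}_{G,b,\mu,K},\mathcal S_\mu)\otimes\overline{\mathbb Q}_\ell$ vanishes for $i<0$. In particular, a local Shimura variety has no compactly supported $\overline{\mathbb Q}_\ell$-cohomology below the middle degree.*

### Earlier results

Stable packets were known in the following cases.

- Classical and closely related groups, by endoscopy [MW, Ar13, Mok, Xu], and recently $G_2$ [G2].
- Regular and non-singular supercuspidal representations for large $p$, by character formulas [DR, FKS].
- For arbitrary $G$, Fu [Fu] constructed a stable combination containing any representation whose Fargues–Scholze parameter is elliptic. Such representations are supercuspidal. Kazhdan–Varshavsky [KV] refined this to an endoscopic decomposition.

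Hansen [Ha26] proved that excursion operators lie in the stable Bernstein centre. For general groups the existence of stable packets has remained a hypothesis, as in [Va]. To my knowledge Theorems A and B were open even for the unipotent discrete series of $E_8$.

Theorem C for local Shimura varieties was known to follow from the open conjecture of Hansen and Scholze that they are Stein. See [St] for its status and for the related conjecture of Koshikawa–Shin.

Members of one packet have the same Fargues–Scholze parameter. I do not prove that the packets are indexed by discrete L-parameters, nor the character identities for proper endoscopic groups.

### Method

We extend each discrete series representation $\pi$ to a sheaf $\mathcal D_\pi$ on $\mathrm{Bun}_G$ by truncating central exponents, in the style of Morel's weight truncation [Mor]. The main result, Theorem 7.1, says that Hecke operators send $\mathcal D_\pi$ to direct sums of such sheaves, without shifts.

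By the Lefschetz formula of [HKW] and Fu's averaging idea, stable averaging is then a projection with non-negative matrix entries. Perron–Frobenius gives Theorem A.

Shifts are excluded by two Artin vanishing theorems, proved with a non-archimedean form of Grauert's bump method. The use of Artin vanishing on Schubert cells to control Hecke operators is inspired by Færgeman–Raskin [FR].

## 2. Sheaves on $\mathrm{Bun}_G$

Until §8, and except in Theorem C, $G$ is quasi-split with connected centre. Then so are its Levi subgroups, and every inner form of $G$ is a $G_b$ with $b$ basic. Fix $\ell\neq p$ prime to the pro-orders of all compact subgroups of all the groups $G_b(F)$, $b\in B(G)$. Fix an isomorphism $\overline{\mathbb Q}_\ell\cong\mathbb C$.

We use the sheaf theory of [HHS], built on [Sc25]. On $\mathrm{Bun}_G$ it is the category $D_{\rm lis}$ of [FS].

### 2.1 Slopes and exponents

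Fix a Borel pair $T\subset B$, and put $N=\dim G/B$. Fix a Weyl- and Galois-invariant inner product on $X_*(T)_{\mathbb R}$, and use it to identify this space with its dual. For a Levi subgroup $M\supset T$, let $A_M$ be its split centre and $\mathfrak a_M=X_*(A_M)_{\mathbb R}$. A vector $\eta\in\mathfrak a_T$ defines a parabolic $P_\eta$ with Levi subgroup $M_\eta$.

For $c\in B(M)$, let $\nu_c\in\mathfrak a_T$ be the Harder–Narasimhan slope, so that a root $\alpha$ has slope $(\alpha,\nu_c)$. For $b\in B(G)$ we take $\nu_b$ dominant and put $d_b=(2\rho,\nu_b)$. Likewise $d_\mu=(2\rho,\mu)$.

The *exponent* $e(\tau)\in\mathfrak a_L$ of an irreducible representation $\tau$ of an inner form of a Levi subgroup $L$ is defined by
$$|\omega_\tau(\eta(\varpi))|=q^{-(\eta,e(\tau))},\qquad \eta\in X_*(A_L).$$
Slopes, exponents and the vectors $\eta$ are always projected to $\mathfrak a_G^\perp$.

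### 2.2 Strata

The functors $i_{b\sharp}\dashv i_b^*\dashv i_{b*}$ and $i_{b!}\dashv i_b^!$ are renormalized as in [Ha23, §1.1]. Thus $i_{b!}\tau$ sits in degree $d_b$, and Verdier duality exchanges the *stalk* $i_b^*$ and the *costalk* $i_b^!$.

A sheaf is *locally finite* if each stalk has total cohomology of finite length. It is *finite* if, in addition, almost all stalks vanish. By [HHS, Thm 1.3.1]:

- costalks of locally finite sheaves have finite length;
- for irreducible $\tau$, the sheaf $i_{b*}\tau$ is locally finite and $i_{b\sharp}\tau$ is finite.

The cone of $i_{b\sharp}\tau\to i_{b!}\tau$ is supported on proper generizations of $b$. These have slopes of smaller norm.

### 2.3 Eisenstein series

For $P=MU$, let $\mathrm{Eis}_P$ be the normalized $!$-Eisenstein functor and $\mathrm{CT}_P$ its right adjoint. They are transitive, and $\mathrm{CT}_P$ preserves local finiteness [HHS, Thm 1.2.1].

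Let $c\in B(M)$ be basic with image $b\in B(G)$. By [HI] and [HHS, §2],
$$\mathrm{Eis}_P(i_{c!}\tau)=i_{b!}\tau,\qquad i_{b\sharp}\tau,\qquad\text{or}\qquad i_{b!}\,\mathrm{Ind}_P\tau,\tag{2.1}$$
according as the roots of $U$ all have positive, negative or zero slope.

For a component of $\mathrm{Bun}_M$, let $\deg$ denote the degree of the vector bundle attached to $\mathrm{Lie}\,U$. A $P$-reduction of $\mathcal E_b$ has $\deg\le d_b$.

### 2.4 Hecke operators

For $V\in\mathrm{Rep}(\hat G)$ we have the Satake sheaf $\mathcal S_V$ and the Hecke operator $T_V$. We also use the kernels
$$\Delta_\mu=j_{\mu!}\mathbf 1[d_\mu](d_\mu/2),\qquad \nabla_\mu=Rj_{\mu*}\mathbf 1[d_\mu](d_\mu/2)$$
attached to the open Schubert cell $\mathrm{Gr}_\mu$. They are finite extensions of shifted Satake sheaves.

By [FS, IX.2], all these operators preserve compact sheaves and universally locally acyclic (ULA) sheaves. Hence they preserve local finiteness. They commute with the action of the centre and with excursion operators. Verdier duality, and passage to adjoints, each exchange the operators $T_{\nabla}$ with the operators $T_\Delta$.

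Let $F'/F$ be a finite extension splitting $G$. Let $\gamma\in W_{F'}$ be a Frobenius element acting on $\mathbf 1(-1)$ by $q_{F'}$. It acts on each Hecke operator. The *weight* of $a\in\mathbb C^\times$ is $2\log|a|/\log q_{F'}$.

Suppose the excursion operators act on $\mathcal A\ne0$ through a parameter $\varphi$. Then
$$\text{the eigenvalues of $\gamma$ on $T_V\mathcal A$ are exactly those of $\varphi(\gamma)$ on $V$.}\tag{2.2}$$
One inclusion is [Ko, Prop. 2.1]. For the other, a polynomial killing $\gamma$ on $T_V\mathcal A$ gives a linear recurrence for the excursion operators $\mathrm{tr}(\varphi(\gamma)^j\mid V)$, so it vanishes at every eigenvalue of $\varphi(\gamma)$.

Given $P=MU$, write $V|_{\hat M}=\bigoplus_m V^m$, where $T_{V^m}$ changes $\deg$ by $m$. Up to a universal sign, this is the grading by $(2\rho_P,\cdot)$. The next lemma is standard; compare [BG].

**Lemma 2.1.** *The functor $T_V\mathrm{Eis}_P$ has a finite $\gamma$-equivariant filtration with graded pieces $\mathrm{Eis}_PT_{V^m}$. Likewise $\mathrm{CT}_PT_V$ has one with graded pieces $T_{V^m}\mathrm{CT}_P$.*

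*Proof.* Pull the Hecke stack back to $\mathrm{Bun}_P$ along its source map. The Iwasawa decomposition stratifies the result by the parts of $\mathrm{Hck}_P$ on which $\deg$ changes by $m$.

The map $\mathrm{Hck}_P\to\mathrm{Hck}_M\times_{\mathrm{Bun}_M}\mathrm{Bun}_P$, formed with the target maps, is locally a base change of $\mathrm{Gr}_P\to\mathrm{Gr}_M$. So the $!$-pushforward of $\mathcal S_V$ along it is the pullback of the constant term of $\mathcal S_V$. This constant term is $\mathcal S_{V^m}$ up to a shift and a Tate twist [FS, VI.7.13].

The shift is the difference of the dimensions of the two components of $\mathrm{Bun}_P$, and is absorbed by the normalization of $\mathrm{Eis}_P$. The twist cancels the one produced by moving $\delta_P^{1/2}$ past $T_{V^m}$, as in the proof of [FS, IX.7.2–3]. The second assertion follows by adjunction. ∎

## 3. Morse theory on perfectoid spaces

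In this section $\Lambda$ is a finite field of characteristic $\ell$, and sheaves are overconvergent étale sheaves of $\Lambda$-modules. Spaces lie over $C$, the tilt of $\widehat{\overline F}$. Normalize $\log$ so that $\log|C^\times|=\mathbb Q$.

Let $W$ be affinoid perfectoid, with Berkovich spectrum $[W]$. The cohomology of a locally closed subset of $[W]$ means that of the derived pushforward of the sheaf to $[W]$. For rational subsets this is étale cohomology. An *affinoid neighbourhood* of a rank one point $x$ is an affinoid perfectoid open containing the closure of $x$.

Let $\mathcal P(W)$ be the set of functions
$$\tfrac1m\log\max(|f_0|,\dots,|f_n|),\qquad f_i\in\mathcal O(W),\quad f_0\in C^\times.$$
It is stable under sums, maxima, positive rational multiples and addition of rational constants. By the lattice form of Stone–Weierstrass, differences of such functions are dense in the continuous functions on $[W]$.

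**Definition.** A sheaf $\mathcal F$ has *index $\le d$* on $W$ if
$$H^i_c(\{\phi>0\},\mathcal F)=0\quad\text{for all }i>d,$$
for every rational $U\subset W$ and every $\phi\in\mathcal P(U)$. It has index $\le d$ *near $x$* if this holds on some affinoid neighbourhood of $x$.

Taking $\phi=1$ shows that index $\le d$ implies $R\Gamma(U,\mathcal F)\in D^{\le d}$.

A closed set $Z\subset[W]$ is *convex* if for each $z\notin Z$ there is $g\in\mathcal P(W)$ with $g<0$ on $Z$ and $g(z)>0$. The sets $\{g\le 0\}$ with $g<0$ on $Z$ are then cofinal among neighbourhoods of $Z$. Zariski closed sets are convex.

**Lemma 3.1.**

(a) *Let $\phi\in\mathcal P(W)$. If $\mathcal F$ has index $\le d$ near each point of $\{\phi\ge0\}$, then $R\Gamma_c(\{\phi>0\},\mathcal F)\in D^{\le d}$. In particular, having index $\le d$ is a local property.*

(b) *If $\mathcal F$ vanishes on a convex set $Z$ and has index $\le d$ near each point outside $Z$, then $R\Gamma(W,\mathcal F)\in D^{\le d}$.*

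*Proof.* (a) Choose functions $\chi_k=u_k-v_k\ge0$ for $1\le k\le m$, with $u_k,v_k\in\mathcal P(W)$, such that:

- $\sum\chi_k\ge1$ on $\{\phi\ge0\}$;
- $\chi_k$ is supported in the interior of an affinoid $U_k$ on which the index is $\le d$.

Let $\psi$ be $\sum u_k$ minus a rational constant, chosen so that $\psi\le0$. Then $\psi_k=\psi-\chi_1-\dots-\chi_k$ lies in $\mathcal P(W)$. For a rational $\varepsilon>0$ and an integer $j\ge0$, put
$$\Phi_k=\max\big(\phi+\varepsilon\psi-(j+1)\varepsilon,\ \ \phi+\varepsilon\psi_k-j\varepsilon\big).$$
As $k$ goes from $0$ to $m$, the open sets $\{\Phi_k>0\}$ decrease from $\{\phi+\varepsilon\psi>j\varepsilon\}$ to $\{\phi+\varepsilon\psi>(j+1)\varepsilon\}$.

The $k$-th difference lies in the support of $\chi_k$. It is therefore the subset $\{\Phi_{k-1}>0\}$ of the rational subset $\{\Phi_k\le0\}$ of $U_k$, and its $R\Gamma_c$ lies in $D^{\le d}$. Descending induction on $j$ gives the same bound for $\{\phi+\varepsilon\psi>0\}$. These open sets increase to $\{\phi>0\}$ as $\varepsilon\to0$.

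(b) We have $R\Gamma(W,\mathcal F)=\varinjlim R\Gamma_c(\{g>0\},\mathcal F)$, over $g\in\mathcal P(W)$ with $g<0$ on $Z$. Apply (a). ∎

**Lemma 3.2.** *Let $W$ be a cofiltered limit of perfections of affinoids étale over $\mathbb A^d_C$. Then constant sheaves have index $\le d$ on $W$.*

*Proof.* By approximation, it suffices to show that $R\Gamma(X,X';\Lambda)\in D^{\le d}$, where $X$ is an affinoid étale over $\mathbb A^d$ and $X'$ is a Weierstrass subdomain. By [Hu, 1.7.2], both are Weierstrass domains in one affine variety $\mathcal X$ of dimension $d$, defined over a finite extension $K$ of $\overline{\mathbb F}_q((t))$.

For a Weierstrass domain $Y$ in $\mathcal X$, let $E_Y$ be the fibre of $R\Gamma(\mathcal X_C,\Lambda)\to R\Gamma(Y,\Lambda)$. Then $R\Gamma(X,X';\Lambda)$ is the cone of $E_X\to E_{X'}$. So it is enough to prove $E_Y\in D^{\le d}$.

The domain $Y$ is the generic fibre of the completion of an affine $\mathcal O_K$-model $j:\mathcal X\hookrightarrow\operatorname{Spec}A$. By the comparison theorem [Hu, §3.5], $E_Y$ has finite cohomology and
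$$R\Gamma(\mathrm{Gal}_K,E_Y)=R\Gamma(\operatorname{Spec}A,j_!\Lambda).$$
This lies in $D^{\le d+1}$ by the affine Lefschetz theorem [ILO, Exp. XV].

Enlarge $K$ so that $\mathrm{Gal}_K$ acts trivially on the top group $H^a(E_Y)$. Then the left side is nonzero in degree $a+1$. Hence $a\le d$. ∎

We shall use the following fact about a torsor under a locally profinite group. Near any rank one point it reduces to a compact open subgroup $H_0$: take any $H_0$ containing the image of the Galois group of the point. If $H_0$ has pro-order prime to $\ell$, cohomology downstairs is the $H_0$-invariant part of cohomology upstairs. Index bounds then descend.

The Beauville–Laszlo map from a Schubert cell of modifications of a basic bundle has open image. So that image contains a basic point [FS, IV.1.19, IV.1.23]. In particular there is an exact sequence
$$0\to\mathcal O^n\to\mathcal O(1)^n\to B_{\rm dR}^+/\xi^n\to0.$$

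Let $Y\subset\mathrm{Gr}_\mu$ be the preimage of a translate of the big cell of the flag variety. It is a product of spaces $B_{\rm dR}^+/\xi^n$. Hence
$$Y=\mathbb B/F^{d},\qquad d=d_\mu,$$
where $\mathbb B=\mathcal{BC}(\mathcal O(1))^d$ is a perfectoid open polydisc. The closed polydiscs $\mathbb B_r$ are subgroups, the groups $H_r=F^d\cap\mathbb B_r$ are pro-$p$, and the quasicompact opens $\mathbb B_r/H_r$ exhaust $Y$.

More generally, a Banach–Colmez space of positive slopes and degree $d$ is the quotient of a perfectoid open polydisc of dimension $d$ by an $F$-vector space [FS, II.2.5, II.3.1].

**Lemma 3.3.** *Let $X$ be a perfectoid space whose rank one points have affinoid neighbourhoods. Let $X\to\mathrm{Gr}_\mu$ be a composite of partially proper open immersions and torsors under locally profinite groups. Then constant sheaves have index $\le d_\mu$ near each point of $X$.*

*Proof.* By the fact on torsors, each point of $X\times_{\mathrm{Gr}_\mu}\mathbb B$ has a neighbourhood as in Lemma 3.2. Now use Lemma 3.1(a) and descend along the $F^d$-torsor to $X$. ∎

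**Lemma 3.4.** *Let $\mathcal E$ be a family of $G$-bundles over an affinoid perfectoid $S$, and let $x\in[S]$ have type $b$. Then $x$ has a rational neighbourhood $U$ that meets only generizations of $b$, and in which the locus $Z$ of type $b$ is convex.*

*Proof.* The first condition holds near $x$ by semicontinuity.

We may pass to a profinite étale cover. Indeed, a neighbourhood of a point above $x$ contains an open and closed subset $U'$ of the preimage of some neighbourhood $U$ of $x$, with $U'\to U$ surjective. The fibrewise maximum of a function in $\mathcal P(U')$ lies in $\mathcal P(U)$, as one sees from characteristic polynomials.

Let $r$ be the rank of the positive-slope part of $\mathrm{ad}\,\mathcal E_b$, and put $\mathcal V=(\bigwedge^r\mathrm{ad}\,\mathcal E)(-d_b)$. Its slopes are $\le0$. The space $H^0(\mathcal V_z)$ has dimension one for $z\in Z$, and is zero for $z\notin Z$.

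By the existence of basic modifications, $\mathcal V_x$ can be made trivial by successive modifications of degree one at distinct untilts of $C$. Semistability is an open condition. So after shrinking and passing to a cover [FS, II.2.19–20], we have
$$\mathcal V=\ker\Big((\lambda_j)_j:\mathcal O^{m+1}\to\bigoplus_j\mathcal O_{y_j}\Big).$$

For $v\in F^{m+1}$ put $\|v\|_z=\max_j|\lambda_j(v)(z)|$. Here the absolute values are rescaled by rational exponents so that $|\varpi|$ does not depend on $j$. By the approximation lemma for untilts, $\max(\log\|v\|,a)$ lies in $\mathcal P(U)$ for every rational $a$.

Write $F^{m+1}=Fe_0\oplus F^m$ with $\|e_0\|_x=0$. Then $\|\cdot\|_x$ is a norm on $F^m$. There are $\theta<1$ and $k$ such that every ball of diameter $\delta$ for this norm is a union of at most $k$ balls of diameter $\le\theta\delta$, at mutual distance $\delta$.

Choose $A>1$ with $A^2\theta^{1/k}<1$. Shrink $U$ so that, for all $z$,
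$$A^{-1}\|\cdot\|_x\le\|\cdot\|_z\le A\|\cdot\|_x\ \text{ on }F^m,\qquad \|e_0\|_z\le A^{-1}.$$
For a ball $D\subset F^m$, put
$$Z_D=\{z:\|e_0+u\|_z=0\text{ for some }u\in D\}.$$
Then $Z=Z_D$ for the unit ball $D$. Let $\hat Z_D$ be the smallest convex set containing $Z_D$.

Let $D=\bigsqcup_{i\le k'} D_i$ be a subdivision as above, and choose $u_i\in D_i$. On $Z_D$, and hence on $\hat Z_D$,
$$\prod_i\|e_0+u_i\|\le A^{k'}\theta\,\delta^{k'}.$$
So at each point of $\hat Z_D$ some index $i$ satisfies $\|e_0+u_i\|\le A\theta^{1/k}\delta<\delta/A$. This index is unique, since $\|u_i-u_j\|\ge\delta/A$ for $i\ne j$.

Thus $\hat Z_D$ is a disjoint union of closed pieces, the $i$-th of which contains $Z_{D_i}$. As $\hat Z_D$ is an intersection of Weierstrass domains, the idempotents of these pieces are uniform limits of functions on $U$. Hence the $i$-th piece is $\hat Z_{D_i}$.

A point $z$ of the hull of $Z$ therefore lies in $\hat Z_D$ for a nested sequence of balls $D$ shrinking to some $u$. Then $\|e_0+u\|_z=0$, so $z\in Z$. ∎

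**Proposition 3.5.** *Let $\mathrm{Gr}_\mu$ parametrize modifications of a basic bundle $\mathcal E_{b_0}$. Let $b\in B(G)$, and let $\tau$ be an admissible $\Lambda$-representation of $G_b(F)$. Let $\mathcal F$ be the pullback to $\mathbb B_r$ of the extension by zero of $\tau$, placed in degree $0$. Then $\mathcal F$ has index $\le\delta:=d_\mu-d_b$.*

*Proof.* We prove the bound near each point $x$, by induction on its type $c$, from generic to special. Take $U$ and its type $c$ locus $Z$ as in Lemma 3.4.

**Case $c=b$.** Here $\mathcal F|_U$ is supported on the affinoid perfectoid $Z$. After shrinking $U$, there is a torsor $\tilde Z\to Z$ under a compact open subgroup of $G_b(F)$ over which the Harder–Narasimhan graded bundle is constant. Over $\tilde Z$ the bundle itself is then isomorphic to $\mathcal E_b$ [FS, II.2.5], and $\mathcal F$ is constant.

The space of isomorphisms with $\mathcal E_b$ lifting the given graded one is $\tilde Z\times\tilde G_b^{>0}$. As a space, the second factor is a positive Banach–Colmez space of degree $d_b$. Let $\mathbb B'$ be its polydisc cover.

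Reading the modification backwards maps $\tilde Z\times\mathbb B'$ to a Schubert cell of dimension $d_\mu$. Over the interior of $U$, this map is as in Lemma 3.3. So, after shrinking $U$ again, constant sheaves have index $\le d_\mu$ on $\tilde Z\times\mathbb T$, where $\mathbb T\subset\mathbb B'$ is a product of $d_b$ circles.

Since $H^{d_b}(\mathbb T,\Lambda)\neq0$, the Künneth formula gives index $\le\delta$ on $\tilde Z$. This descends to $Z$.

**Case $c\ne b$.** Here $\mathcal F$ vanishes on $Z$, and has index $\le\delta$ near each point outside $Z$. Let $W\subset U$ be rational, let $\phi\in\mathcal P(W)$, and put $W_s=\{\phi\le s\}$. By Lemma 3.1(b), $W$ and $W_0$ have no cohomology above degree $\delta$. It remains to extend a given class $\alpha_0\in H^\delta(W_0,\mathcal F)$ to $W$.

We first descend to a finite level. Choose an open subgroup $H\subset H_r$ preserving $W$, $\phi$ and $\alpha_0$. The space $W/H$ is quasicompact, separated and étale over $\mathrm{Gr}_\mu$. So the action of a small open pro-$p$ subgroup $K\subset G_{b_0}(F)$ lifts to it [Sc17, 11.23]. Shrink $K$ so that it fixes $\phi$ and $\alpha_0$.

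Embed $K$ in a rigid congruence subgroup $\mathcal G\subset GL_n$ that is a closed polydisc. Put
$$\mathcal Y=(W/H\times\mathcal G)/K.$$
This is a spatial diamond, cohomologically smooth over $\mathrm{Bun}_G$. Hence $\mathcal F$ is ULA on it [FS, IV.1.19, V.7.1]. The group $I(s)=H^\delta(\mathcal Y_{\phi\le s},\mathcal F)$ is a direct summand of $H^\delta(W_s,\mathcal F)$, compatibly with restriction.

The ULA property has two consequences.

(i) *$I(s)$ is finite for rational $s$.* It is dual to compactly supported cohomology of the ULA sheaf $\mathbb D\mathcal F$ on a quasicompact open.

(ii) *For real $s$, every class on the open set $\mathcal Y_{\phi<s}$ vanishes on the intersection of that set with some neighbourhood of $Z$.*

To prove (ii), let $A$ be a large open annulus with coordinate $t$, and let $j$ be the inclusion of the partially proper open $\{\log|t|<s\}$. Then $Rj_*\Lambda$ is the constant sheaf on the closure of this open. By [FS, IV.2.19],
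$$R(1\times j)_*\mathcal F=\mathcal F\boxtimes Rj_*\Lambda\quad\text{on }\mathcal Y\times A.$$
Restrict this to the adic open subset $\{\log|t|=\phi\}$, which is smooth and surjective over $\mathcal Y$. It follows that $\mathcal Y_{\phi<s}$ has the same cohomology as a closed subset of $\mathcal Y$ containing it. That subset is quasicompact, and $\mathcal F$ vanishes on $Z$. This proves (ii).

Let $s^*$ be the supremum of the rational $s$ such that $\alpha_0$ lifts to $I(s)$. By continuity $s^*>0$. Suppose that $s^*$ is finite.

By (i) there is a compatible system of lifts for $s<s^*$, and hence a lift $\alpha$ on $\mathcal Y_{\phi<s^*}$. By (ii) and Mayer–Vietoris, its pullback to $[W]$ extends to an open set $\{\phi<s^*\}\cup\Omega$, where $\Omega$ is an open neighbourhood of $Z\cap[W]$.

Choose $g\in\mathcal P(W)$ with $g<0$ on $Z\cap [W]$ and $\{g\le0\}\subset\Omega$. Rescale it so that $g<s^*$ everywhere. The compact set $\{\phi+g\le s^*\}$ contains $W_0$ and lies in $\{\phi<s^*\}\cup\Omega$. So the same holds for $\{\phi+g\le s\}$, for some rational $s>s^*$.

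Inside $W_s$, the set $\{\phi+g\ge s\}$ misses $Z$. By Lemma 3.1(a), $\alpha$ extends from $W_s\cap\{\phi+g\le s\}$ to $W_s$. Projecting to $I(s)$ contradicts the definition of $s^*$. Hence $s^*=\infty$. ∎

## 4. Two vanishing theorems

**Theorem 4.1.** *Let $b_0$ be basic, and let $\pi$ be an irreducible $\ell$-integral $\overline{\mathbb Q}_\ell$-representation of $G_{b_0}(F)$. Put $c_G=1+\operatorname{rank}G$.*

(a) *For basic $b$ and every $V$, we have $i_b^*T_Vi_{b_0!}\pi\in D^{\ge-c_G}$.*

(b) *For every $b$ and every $\mu$, we have $i_b^*T_{\nabla_\mu}i_{b_0!}\pi\in D^{\le N}$.*

*Proof.* Choose an admissible lattice in $\pi$ over the integers $\mathcal O$ of a finite extension of $\mathbb Q_\ell$. Hecke operators preserve ULA sheaves. So the invariants of the resulting stalks under open pro-$p$ subgroups are perfect $\mathcal O$-complexes. It therefore suffices to prove both bounds for admissible representations over the residue field $\Lambda$.

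**(a)** For the moment let $b$ be arbitrary. Let $X_{\le\mu}$ be the space of modifications $\mathcal E_b\dashrightarrow\mathcal E_{b_0}$ bounded by $\mu$, and $X_\mu$ its open stratum. Then $X_\mu$ is a $G_{b_0}(F)$-torsor over an open subset of $\mathrm{Gr}_\mu$.

An embedding $G\subset SL_n$ embeds $X_{\le\mu}$ in $\mathcal{BC}(\mathcal W)$. Here $\mathcal W$ is the Hom bundle of the two associated vector bundles, twisted by a large multiple of the leg, so that its slopes are $\ge1$. Write $\mathcal{BC}(\mathcal W)=\mathbb B/F^a$ with $\mathbb B=\mathcal{BC}(\mathcal O(1))^{a'}$. Let $W$ be the preimage of $X_{\le\mu}$ in a closed polydisc $\mathbb B_r$, and put $H_r=F^a\cap\mathbb B_r$.

Two kinds of conditions define $W$.

- The equations of $G$ say that certain sections of vector bundles on the curve vanish. This can be tested at infinitely many untilts of $C$.
- The pole bounds in representations of $G$ say that successive Laurent coefficients at the leg vanish.

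Both are Zariski closed conditions, since Zariski closedness is invariant under tilting [BS, 7.4–7.5]. So $W$ is affinoid perfectoid, and the complement of the preimage of $X_\mu$ is Zariski closed in it. Lemmas 3.3 and 3.1(b) give $R\Gamma(W,j_{\mu!}\Lambda)\in D^{\le d_\mu}$.

A Satake sheaf is an extension of sheaves $j_{\mu'!}\Lambda[d_{\mu'}+k]$ with $k\ge0$. We have shown that
$$X_{\le\mu}\text{ is exhausted by quasicompact opens }X_r=W/H_r\text{ with }R\Gamma(X_r,\mathcal S_V)\in D^{\le0}.\tag{4.1}$$

Now let $b$ be basic. By Verdier duality it suffices to show that
$$R\Gamma\big([X_{\le\mu}/(K\times G_{b_0}(F))],\ \mathcal S_V\otimes\pi^\vee\big)\in D^{\le c_G}$$
for all $V$ and all open pro-$p$ subgroups $K\subset G_b(F)$.

The action of $G_{b_0}(F)$ on its extended building reduces this, at the cost of at most $\operatorname{rank}G$ degrees, to the quotients by $K\times J$ with $J$ compact. The $K\times J$-stable quasicompact opens are cofinal with the $X_r$. By (4.1), their cohomology in positive degrees is pro-zero. So the inverse limit lies in $D^{\le1}$, which proves (a).

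**(b)** Let $\tau$ be an admissible representation of $G_b(F)$. We first show that
$$i_{b_0}^*T_{\nabla_\mu}i_{b!}\tau\in D^{\le N}.\tag{4.2}$$
Up to replacing $\mu$ by its dual, the invariants of this complex under a small open $K\subset G_{b_0}(F)$ are $R\Gamma([\mathrm{Gr}_\mu/K],\mathcal F)[\delta]$. Here $\mathcal F$ and $\delta$ are as in Proposition 3.5, and we use [FS, IV.2.19] to commute $Rj_{\mu*}$ with the tensor product.

The special fibre of the flag variety is covered by $N+1$ general translates of the big cell. Their tubes give a $K$-stable cover of $\mathrm{Gr}_\mu$ by $N+1$ opens.

Each intersection of these opens is exhausted by quotients by $H_r$ of rational subsets of $\mathbb B_r$. By Proposition 3.5 these have cohomology in degrees $\le\delta$. As in (a), the higher cohomology of a $K$-stable exhaustion is pro-zero. The $K$-equivariant cohomology groups are finite by the ULA property, so there is no $\varprojlim^1$ term. The Čech spectral sequence now gives (4.2).

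By duality, $i_{b_0}^*T_{\Delta_\lambda}i_{b*}\tau\in D^{\ge-N}$ for every $\lambda$. By adjunction,
$$R\mathrm{Hom}(i_b^*T_{\nabla_\mu}i_{b_0!}\pi,\tau)\in D^{\ge-N}$$
for every admissible $\tau$. Take $\tau$ to be the top cohomology group of the first argument. ∎

**Proof of Theorem C.** The proof of (4.1) used descent only along pro-$p$ torsors. So it applies to every $G$ and every $\ell\neq p$. Take $b_0=1$.

The preimage of a given quasicompact open of $\mathrm{Sht}_{G,b,\mu,K}$ lies in some $X_r$, and $X_r$ is stable under an open pro-$p$ subgroup $K'\subset K$. By (4.1) and Verdier duality, $R\Gamma_c(X_r/K',\mathcal S_\mu)\in D^{\ge0}$. This holds first modulo $\ell$, and hence $\ell$-adically.

So every class of negative degree dies at some deeper level $K'$. With rational coefficients, pullback to a deeper level is injective. ∎

## 5. Discrete sheaves

From now on the coefficients are $\overline{\mathbb Q}_\ell$, and $A_G(F)$ acts with unitary generalized eigencharacters. For non-basic $b$, call an irreducible representation $\tau$ of $G_b(F)$ *positive*, *neutral* or *negative* according to the sign of $(\nu_b,e(\tau))$.

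**Definition.** A locally finite sheaf is *semi-discrete* if:

- the constituents of its basic stalks are discrete series;
- the constituents of its non-basic stalks are positive;
- the constituents of its non-basic costalks are negative or neutral.

It is *discrete* if, in addition, no neutral constituent occurs.

**Lemma 5.1.** *Restriction to the basic locus is an equivalence from semi-discrete sheaves to locally finite complexes with discrete series constituents.*

*Proof.* For semi-discrete $\mathcal A,\mathcal A'$ and non-basic $b$, central characters give $R\mathrm{Hom}(i_b^*\mathcal A,i_b^!\mathcal A')=0$. This proves full faithfulness.

To extend $\mathcal A$ across a stratum $b$ with open complement $j$, take the fibre of the map
$$j_*\mathcal A\longrightarrow i_{b*}(\text{non-positive part of }i_b^*j_*\mathcal A).$$
Do this successively for all strata. ∎

Write $\mathcal D_\pi$ for the semi-discrete extension of a discrete series representation $\pi$. The next result extends Casselman's criterion to $\mathrm{Bun}_G$.

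**Proposition 5.2.** *Let $\mathcal A$ be semi-discrete. Let $r\in(0,\infty]$ be such that its costalks at the non-basic $b$ with $|\nu_b|<r$ have no neutral constituent. Let $\eta\ne0$. Let $\mathcal B$ be a finite sheaf on a component of $\mathrm{Bun}_{M_\eta}$ of central slope $\bar\nu$, with a single $A_{M_\eta}$-exponent $e$. Suppose that*
$$(\eta,e)>0,\qquad\text{or}\qquad(\eta,e)=0\ \text{ and }\ (\eta,\bar\nu)<r|\eta|.\tag{5.1}$$
*Then $R\mathrm{Hom}(\mathrm{Eis}_{P_\eta}\mathcal B,\mathcal A)=0$.*

*Proof.* We may take $\mathcal B=i_{c!}\tau$ with $\tau$ irreducible. Put $\nu=\nu_c$ and replace $e$ by $e(\tau)$. This does not change the pairings with $\eta$. We induct on $|\nu|$, which ranges over a discrete set.

If $\nu=0$, use (2.1), second adjointness and Casselman's criterion for the basic stalk of $\mathcal A$.

If $\eta\in\mathbb R_{>0}\nu$, the Eisenstein series is $i_{b!}\tau$. Either $\tau$ is positive, or it is neutral and $|\nu|<r$. So it is orthogonal to the costalk.

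If $\eta\in\mathbb R_{<0}\nu$, the Eisenstein series is $i_{b\sharp}\tau$ with $\tau$ non-positive. So $\tau$ is orthogonal to the stalk.

Now let $\eta$ and $\nu$ be independent, and let $L$ be their common centralizer. Then $c$ comes from a basic class $c_L\in B(L)$. Put $\eta_1=\nu$ if $(\nu,e)>0$, and $\eta_1=-\nu$ otherwise. Let
$$\eta_t=(1-t)\eta+t\eta_1.$$
Condition (5.1) holds for every $\eta_t$. Indeed $(\eta_t,e)\ge0$. If equality holds for some $0<t<1$, then $(\eta,e)=0$ and $\eta_1=-\nu$, and in that case $(\eta_t,\nu)/|\eta_t|$ decreases with $t$. The case $t=1$ is clear.

Let $c_t$ be the image of $c_L$ in $B(M_{\eta_t})$. For $t<1$ put
$$E_t=R\mathrm{Hom}(\mathrm{Eis}_{P_{\eta_t}}i_{c_t!}\tau,\mathcal A).$$
For $t'\ne t$ close to $t$, the parabolic $P_{\eta_{t'}}$ is contained in $P_{\eta_t}$ and has Levi subgroup $L$. Its intersection with $M_{\eta_t}$ is the parabolic defined by $\nu$ or by $-\nu$. By transitivity and (2.1), the Eisenstein series at $t'$ is $\mathrm{Eis}_{P_{\eta_t}}$ applied to $i_{c_t!}\tau$ or to $i_{c_t\sharp}\tau$.

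The cone of $i_{c_t\sharp}\tau\to i_{c_t!}\tau$ has the same central slope and central exponent for $M_{\eta_t}$. It is supported on slopes of smaller norm. By induction $E_{t'}\cong E_t$. So $E_t$ is independent of $t\in[0,1)$.

For $t$ close to $1$, the Eisenstein series is $\mathrm{Eis}_{P_{\eta_1}}(i_{c_1!}\mathrm{Ind}\,\tau)$. This falls under the proportional cases, so $E_t=0$. ∎

The same induction, together with [FS, IX.7.2–3], shows that $\mathrm{Eis}_P$ is compatible with Fargues–Scholze parameters. Hence so is $\mathrm{CT}_P$.

**Corollary 5.3.**

(a) *A locally finite sheaf $\mathcal A$ is discrete if and only if, for every $\eta\neq0$, all $A_{M_\eta}$-exponents $e$ of $\mathrm{CT}_{P_\eta}\mathcal A$ satisfy $(\eta,e)<0$.*

(b) *Hecke operators preserve discrete sheaves.*

(c) *Let $\tau$ be a constituent of a non-basic stalk $i_b^*\mathcal D_\pi$, and let $P=P_{\nu_b}$. Then $(2\rho_P,e(\tau))>0$.*

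*Proof.* In (a), necessity is Proposition 5.2 with $r=\infty$. Sufficiency follows from the three cases of (2.1) and Casselman's criterion. Part (b) follows from (a) and Lemma 2.1.

For (c), apply Proposition 5.2 to the parabolic opposite to $P$. It gives $(\eta,e(\tau))\ge0$ on the whole open chamber of $P$. Since $e(\tau)\ne0$, the inequality is strict there, and in particular at $2\rho_P$. ∎

## 6. The lowest Frobenius weight

Fix a discrete series representation $\pi$ of $G_{b_0}(F)$, with $b_0$ basic, whose central character has finite order on $A_G(F)$.

Such a $\pi$ is $\ell$-integral. Indeed, divide $G_{b_0}(F)$ by a cocompact lattice of $A_G(F)$ acting trivially on $\pi$. The quotient $\bar G$ has a torsion-free cocompact lattice $\Gamma$ [BH]. The trace of the Euler–Poincaré function of $\pi$ [SS] on $C^\infty(\Gamma\backslash\bar G)$ is a nonzero multiple of $d(\pi)$. So some constituent of this integral representation has the same cuspidal support as $\pi$. Integrality depends only on the cuspidal support [DHKM, §1].

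Let $\varphi$ be the Fargues–Scholze parameter of $\pi$. Conjugate the semisimple part of $\varphi(\gamma)$ to an element $t\in\hat T$ such that $\theta(t)$ has weight $-(\theta,y)$ for all $\theta\in X_*(T)$, with $y$ dominant. Let $\hat M_y\subset\hat G$ be the Levi subgroup whose roots are orthogonal to $y$.

Choose $\mu_0$ in the coroot lattice such that every root, and every Weyl translate of every $2\rho_P$, has the same sign ($+$, $0$ or $-$) on $\mu_0$ as on $y$. Then $\mu_0$ is a character of $\hat M_y$.

For a locally finite sheaf $\mathcal A$ whose constituents all have parameter $\varphi$, define
$$L_n\mathcal A=\text{the summand of }T_{V_{n\mu_0}}\mathcal A\text{ on which }\gamma\text{ has weight }-n(\mu_0,y).$$
By (2.2) this is the lowest weight. The functor $L_n$ commutes with each $T_V$ and preserves the components of $\mathrm{Bun}_G$.

Let $P=MU$, and let $\tau$ be an irreducible representation on a stratum of $\mathrm{Bun}_M$ whose parameter induces $\varphi$. The vector attached to $\tau$ in place of $y$ is a Weyl translate $wy$. The only weight $\theta$ of $V_{n\mu_0}$ with $(\theta,wy)=n(\mu_0,y)$ is $nw\mu_0$. So, in Lemma 2.1, only one graded piece contributes to $L_n$. That piece changes $\deg$ by $nm_\tau$, where $m_\tau=\pm(2\rho_P,w\mu_0)$.

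**Lemma 6.1.**

(a) *The integer $m_\tau$ has the same sign as $(2\rho_P,e(\tau))$.*

(b) *Given $V$ and $b$, the map $i_b^*L_nT_Vi_{b_0!}\pi\to i_b^*L_nT_V\mathcal D_\pi$ is an isomorphism for $n\gg0$.*

*Proof.* Let $Q$ be a locally finite sheaf with parameter $\varphi$ that vanishes on the basic locus. Suppose that every constituent $\tau$ of every stalk $i_c^*Q$ has $m_\tau>0$ for $P=P_{\nu_c}$.

By (2.1) and Lemma 2.1, on a quasicompact open the sheaf $L_nT_VQ$ is a finite extension of Eisenstein series from components with $\deg\ge n-C_V$. Here $C_V$ depends only on $V$. Their stalks at $b$ vanish once $n-C_V>d_b$. So
$$i_b^*L_nT_VQ=0\qquad(n\gg0).\tag{6.1}$$

Parameters are compatible with central characters [FS, IX.0.5]. Hence $m_\tau$ has the sign of $s_0\cdot(2\rho_P,e(\tau))$, where $s_0=\pm1$ depends only on the conventions for $\mathbb G_m$. We determine $s_0$ using the constant sheaf $\mathbf 1$ on $\mathrm{Bun}_{PGL_2}$.

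Its non-basic stalks are shifts of $\delta_B^{-1/2}$, which has exponent $-\rho$. Suppose $s_0=-1$. Then (6.1) and Theorem 4.1(a) put the basic stalks of $L_n\mathbf 1$ in degrees $\ge-2$ for large $n$. But $T_V\mathbf 1=R\Gamma(\mathrm{Gr},\mathcal S_V)\otimes\mathbf 1$, so $L_n\mathbf 1$ sits in degree $-d_{n\mu_0}$, which tends to $-\infty$. Hence $s_0=1$, proving (a).

Part (b) is (6.1) for the cone of $i_{b_0!}\pi\to\mathcal D_\pi$, using (a) and Corollary 5.3(c). ∎

**Lemma 6.2.** *The complex $\nabla_\lambda$ lies in perverse degrees $[0,N]$. Apart from one copy of $\mathcal S_{V_\lambda}$, its constituents are sheaves $\mathcal S_{V_{\lambda'}}$ with $\lambda'<\lambda$, twisted into strictly positive weights. If $\lambda=\theta+2\rho^\vee$ with $\theta$ dominant, then $\mathcal S_{V_\theta}(-N)$ occurs in ${}^pH^N(\nabla_\lambda)$.*

*Proof.* By [FS, VI.6.7] we may compute on the Witt vector Grassmannian [Zh], over a finite field with $q'$ elements. The cell is covered by $N+1$ affine opens, which gives the amplitude. The assertion on weights is [BBD, §§5.1–5.4].

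For regular $\lambda$, Macdonald's formula for the Satake transform reads
$$[\Delta_\lambda]=\sum_{S}(-q')^{-|S|}\,\chi_{\lambda-\sum_{\alpha^\vee\in S}\alpha^\vee}.$$
Here $S$ runs over sets of positive coroots and $\chi$ denotes Weyl characters. So $\mathcal S_{V_\theta}(N)$ occurs in ${}^pH^{-i}(\Delta_\lambda)$ for some $i\le N$.

The $\theta$-weight functor sends ${}^pH^{-i}(\Delta_\lambda)$ to $H_c^{2m-i}(S_\theta\cap\mathrm{Gr}_\lambda)(m)$. Here $S_\theta$ is the semi-infinite orbit and $m=(\rho,\lambda+\theta)$ is the dimension of the intersection. By Deligne's divisibility theorem [SGA7, XXI, 5.2.2], the Frobenius eigenvalues on this group are $q'^{-i}$ times algebraic integers. One of them is $q'^{-N}$, so $i=N$. Now dualize. ∎

**Proposition 6.3.** *Given $V$ and $b$, for $n\gg0$ the complex $i_b^*L_nT_V\mathcal D_\pi$ lies in degrees $\le0$. If $b$ is basic, it lies in degrees $[-c_G,0]$.*

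*Proof.* By Lemma 6.1 we may replace $\mathcal D_\pi$ by $\mathcal A=i_{b_0!}\pi$. The lower bound is then Theorem 4.1(a).

For the upper bound, we first describe the weight summands of Hecke operators in terms of $\hat M_y$. The Hecke operators together with $\gamma$ give an action of $\mathrm{Perf}(\hat G/\hat G)$ [FS, X.1.1].

The derived group of $\hat G$ is simply connected. So the Steinberg map is flat with smooth target. Its fibre $\mathcal X$ through $t$ maps equivariantly to $\hat G/Z_{\hat G}(t)$, and hence to $\hat G/\hat M_y$.

Each representation $R$ of $\hat M_y$ thus gives an equivariant vector bundle on $\mathcal X$, which is a perfect complex $\tilde R$ on $\hat G/\hat G$. Let
$$a(R)\in\mathbb Z\cup\{-\infty\}$$
be the top cohomological degree of $i_b^*(\tilde R*\mathcal A)$.

The equations of $\mathcal X$ act by zero on $\mathcal A$. So $\mathcal O_{\mathcal X}*\mathcal A$ is the sum of $\mathcal A$ and of shifts $\mathcal A[j]$ with $j>0$. Consequently, for any $V'$, the top degree of the weight $k$ part of $i_b^*T_{V'}\mathcal A$ is $a(R)$, where $R\subset V'|_{\hat M_y}$ is the part on which $t$ has weight $k$. Likewise the top degree of $i_b^*L_nT_V\mathcal A$ is $a(V\otimes n\mu_0)$.

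Let $R_\theta$ be the irreducible representation of $\hat M_y$ of highest weight $\theta$. It suffices to show that
$$a:=\sup_\theta\ \limsup_{n\to\infty}\ a(R_{\theta+n\mu_0})\le0.$$

For large $n$, the weight $\theta+n\mu_0$ is dominant for $G$, and $R_{\theta+n\mu_0}$ is the lowest Frobenius weight part of $V_{\theta+n\mu_0}$. By Lemma 6.2, the corresponding summand is unchanged if we replace the Satake sheaf by $\nabla_{\theta+n\mu_0}$. Theorem 4.1(b) therefore gives $a\le N$.

Assume $a>-\infty$, and choose $\theta$ attaining the supremum. Put
$$\lambda_n=\theta+n\mu_0+2\rho^\vee,\qquad k_n=2N-(\theta+n\mu_0,y).$$
Filter the weight $k_n$ part of $i_b^*T_{\nabla_{\lambda_n}}\mathcal A$ by the perverse truncations of $\nabla_{\lambda_n}$. By Lemma 6.2, the representations $R_\xi$ that contribute satisfy
$$\xi\le\lambda_n,\qquad(\lambda_n-\xi,y)\le(2\rho^\vee,y)+2N.$$
As $\xi$ is dominant for $\hat M_y$, these conditions confine $\xi-n\mu_0$ to a finite set independent of $n$.

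So for large $n$, the contribution of ${}^pH^i(\nabla_{\lambda_n})[-i]$ lies in degrees $\le a+i$. For infinitely many $n$, the constituent $\mathcal S_{V_{\theta+n\mu_0}}(-N)$ of ${}^pH^N$ contributes a nonzero group in degree $a+N$. The pieces with $i<N$ lie in lower degrees, and ${}^pH^N[-N]$ is the last quotient of the filtration. So this group survives.

Theorem 4.1(b) now gives $a+N\le N$. ∎

## 7. Hecke operators on discrete sheaves

### 7.1 The Lefschetz formula

Fix a unitary character of $A_G(F)$. The elliptic characters of the discrete series of $G_b(F)$ with this central character are orthonormal for the elliptic inner product. Let $\mathrm{St}$ denote averaging over the conjugacy classes in each elliptic stable class. It is an orthogonal projection.

Let $V$ be irreducible, with $T_V$ carrying the component of the basic point $b$ to that of the basic point $b'$. By [HKW, Thm 6.5.2], for $\pi$ of finite length the elliptic character of $i_{b'}^*T_Vi_{b*}\pi$ is
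$$(t_V\Theta_\pi)(g)=\epsilon(G_b)\epsilon(G_{b'})\sum_{g'}\ \sum_{\lambda\mapsto\mathrm{inv}(g,g')}\dim V^\vee[\lambda]\ \Theta_\pi(g').\tag{7.1}$$
Here $g'$ runs over the conjugacy classes of $G_b(F)$ stably conjugate to $g$, and $\lambda\in X_*(T_g)$. The invariant $\mathrm{inv}(g,g')$ identifies these classes with a coset of the finite group
$$\mathfrak D_g=\ker\big(X_*(T_g)_{\mathrm{Gal}}\to\pi_1(G)_{\mathrm{Gal}}\big).$$
This coset contains the images of all weights of $V^\vee$. Extend $t_V$ additively in $V$.

We claim that **$t_V\Theta_\pi$ is also the elliptic character of $i_{b'}^*T_V\mathcal D_\pi$.**

It suffices to show that $i_{b'}^*T_Vi_{c!}\tau$ has zero elliptic character for $c$ non-basic and $\tau$ irreducible. Twist $\tau$ by a positive-dimensional torus of unramified characters $\chi$ that are trivial on $A_G(F)$. The resulting family of stalks is ULA over the coordinate ring of this torus.

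For elliptic $g$ and a small open $K$ normalized by $g$, the trace of $g$ on $K$-invariants is therefore a regular function of $\chi$. A power of $g$ lies in $K\cdot A_G(F)$, so this function takes countably many values and is constant. Hence the elliptic character does not depend on $\chi$.

On the other hand, the Fargues–Scholze parameter varies with $\chi$. Representations with different cuspidal supports have orthogonal elliptic characters [SS, III.4]. So the character is orthogonal to itself, which proves the claim.

### 7.2 The main theorem

**Theorem 7.1.**

(a) *Every semi-discrete sheaf is discrete.*

(b) *For every discrete series $\pi$ and every $V$, the sheaf $T_V\mathcal D_\pi$ is a finite direct sum of sheaves $\mathcal D_\sigma$, without shifts.*

(c) *Write $\sigma\sim\pi$ if $\mathcal D_\sigma$ occurs in some $T_V\mathcal D_\pi$. This is an equivalence relation. Each class meets $\mathrm{Disc}(G_b)$ in a finite set $\Pi$. On the span of the elliptic characters of $\Pi$, the operator $\mathrm{St}$ is the orthogonal projection onto $S_\Pi$.*

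*Proof.* We induct on the semisimple rank; the case of tori is clear. By an unramified unitary twist, we may always assume that central characters have finite order on $A_G(F)$.

**Step 1: proof of (a).** Suppose some $\mathcal D_\pi$ has a neutral constituent in a non-basic costalk. Choose $\pi$ and $b$ with $r=|\nu_b|$ minimal. Then Proposition 5.2 applies with this $r$. Let $E\ne0$ be the neutral part of $i_b^!\mathcal D_\pi$, and let $E'$ be the neutral part of $i_b^!\mathcal D_{\pi^\vee}$.

Let $j$ be the inclusion of the proper generizations of $b$. By minimality of $r$, the sheaves $j^*\mathcal D_\pi$ and $j^*\mathcal D_{\pi^\vee}$ are Verdier dual. Also $E[1]$ is the neutral part of $i_b^*j_*j^*\mathcal D_\pi$, and similarly for $E'$. Since $i_b^!j_!=i_b^*j_*[-1]$, we obtain
$$E'\cong E^\vee[-1].$$
Replacing $\pi$ by $\pi^\vee$ if necessary, we may assume that
$$H^i(E)\ne0\quad\text{for some }i\ge1.$$

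Let $P=P_{\nu_b}$, with Levi subgroup $M$, and let $e$ be an exponent of $E$. By Proposition 5.2, $(\eta,e)\le0$ on the open chamber of $P$, and equality forces $(\eta,\nu_b)\ge r|\eta|$. Equality holds at the interior point $\nu_b$, so $e=0$. Then every $\eta$ in the chamber is proportional to $\nu_b$. So $P$ is maximal.

Let $\mathcal C$ be the part of $\mathrm{CT}_P\mathcal D_\pi$ with $A_M$-exponent zero. By Proposition 5.2 it vanishes on components with $\deg<d_b$. Let $\mathcal C_0$ be its restriction to $\deg=d_b$. One of the basic stalks of $\mathcal C_0$ is $E$.

We claim that $\mathcal C_0$ is semi-discrete on $\mathrm{Bun}_M$. Let $\eta'\neq0$ be orthogonal to $\mathfrak a_M$, and put $\eta=\nu_b+\varepsilon\eta'$ with $\varepsilon>0$ small. Consider a finite sheaf on $\mathrm{Bun}_{M_\eta}$ whose exponent $e'$ and central slope $\bar\nu$ project to $0$ and $\nu_b$ in $\mathfrak a_M$. If $(\eta',\bar\nu)\le0$, then
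$$(\eta,\bar\nu)\le r^2<r|\eta|.$$
So (5.1) holds whenever $(\eta',e')>0$, or $(\eta',e')=0$ and $(\eta',\bar\nu)\le0$. By transitivity and the three cases of (2.1) for $M$, this gives the three conditions defining semi-discreteness.

By induction, $\mathcal C_0$ is discrete. Also by induction, the Hecke operators of $M$ are exact on discrete sheaves, for the t-structure transported from the basic locus.

By Lemmas 2.1 and 6.1(a), the exponent zero part of $\mathrm{CT}_PL_n\mathcal D_\pi$ is the weight $-n(\mu_0,y)$ summand of $T_{(V_{n\mu_0})^0}\,\mathcal C$. So it vanishes for $\deg<d_b$. For $\deg=d_b$, exactness and (2.2) show that it has a basic stalk with nonzero cohomology in degree $i$.

Now choose an irreducible $V$ with a large extremal weight in $X_*(A_M)$, such that its lowest piece $V^m$ is one-dimensional and $m<-d_b$. Then $T_{V^m}$ is a translation of $\mathrm{Bun}_M$.

On components with $\deg=d_b+m$, only this piece contributes to the exponent zero part of $\mathrm{CT}_PT_VL_n\mathcal D_\pi$. So that part has a basic stalk with nonzero cohomology in degree $i$. Since $d_b+m<0$, formula (2.1) identifies this stalk with a summand of $i_{b'}^*T_VL_n\mathcal D_\pi$, where $b'$ lies in a finite set independent of $n$.

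As $i\ge1$, this contradicts Proposition 6.3.

**Step 2: $T_V\mathcal D_\pi$ is a direct sum of shifts of sheaves $\mathcal D_\sigma$.** It is discrete, by Step 1 and Corollary 5.3(b).

Let $z_1,\dots,z_k$ be a basis of a cocompact lattice in $A_G(F)$. Let $\mathsf K$ be the iterated fibre of the central operators $z_j-\omega_\pi(z_j)$. Then $\mathcal D_\pi$ is a summand of $\mathsf K\mathcal D_\pi$, so $T_V\mathcal D_\pi$ is a summand of $\mathsf KT_V\mathcal D_\pi$.

The basic stalks of the latter are derived eigenspaces of the lattice. They therefore come from the derived category of representations on which the lattice acts through $\omega_\pi$. In that category, discrete series have no higher extensions [Me]. So these stalks are sums of shifts of irreducible representations. Apply Lemma 5.1.

**Step 3: the shifts are differences of a function.** Suppose $\mathcal D_\sigma[k]$ is a summand of $T_V\mathcal D_\pi$.

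The sheaf $L_n\mathcal D_\sigma$ is discrete, and nonzero by (2.2). By Proposition 6.3 for $\sigma$, when $n$ is large it has a nonzero basic stalk in degrees $\le0$. But $L_n\mathcal D_\sigma[k]$ is a summand of $L_nT_V\mathcal D_\pi$. So Proposition 6.3 for $\pi$ gives
$$k\le c_G.$$

The algebra $\mathrm{Ext}^*(\mathcal D_\sigma,\mathcal D_\sigma)$ is the same exterior algebra for all $\sigma$, and distinct $\mathcal D_\sigma$ are orthogonal. By adjunction, $\mathcal D_\pi[-k]$ is therefore a summand of $T_{V^\vee}\mathcal D_\sigma$. So "occurring up to shift" is an equivalence relation. We denote it by $\sim$; by Step 5 it is the relation in (c).

Suppose $\mathcal D_\sigma[k']$ also occurs, in $T_{V'}\mathcal D_\pi$. Then $\mathcal D_\pi[j(k-k')]$ occurs in a Hecke translate of $\mathcal D_\pi$ for every integer $j$. The bound $c_G$ forces $k=k'$. Thus there is an integer-valued function $h$ such that all shifts are given by
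$$k=h(\sigma)-h(\pi).$$

**Step 4: proof of (c).** Fix a basic $b$. By §7.1, in the orthonormal basis $(-1)^{h(\pi)}\Theta_\pi$ each $t_V$ has non-negative entries. Moreover $\sigma\sim\pi$ if and only if some $t_V$ has a positive $(\sigma,\pi)$ entry.

Take $V_0=\mathbf 1\oplus\hat{\mathfrak g}$. By (7.1), on each stable class $t_{V_0}/\dim V_0$ is convolution with a probability measure on $\mathfrak D_g$. Its support contains $0$ and the images of the coroots, which generate $\mathfrak D_g$. Only finitely many groups and measures occur.

So $\mathrm{St}$ is a polynomial in $t_{V_0}$, and it is also the limit of $(t_{V_0}/\dim V_0)^n$. Hence:

- $\mathrm{St}$ preserves finite combinations of discrete series characters;
- its entries $\mathrm{St}_{\sigma\pi}$ are non-negative;
- they vanish unless $\sigma\sim\pi$.

Extend $d$ linearly to such combinations. In the local character expansion of a discrete series, the term of homogeneity degree zero is a fixed nonzero multiple of the formal degree [HC]. Stable averaging preserves homogeneity. Therefore
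$$d\circ\mathrm{St}=d.\tag{7.2}$$
In particular $\mathrm{St}_{\sigma\sigma}=\|\mathrm{St}\,\Theta_\sigma\|^2>0$.

Let $\sigma\sim\pi$ in $\mathrm{Disc}(G_b)$, and choose an irreducible $V$ with $(t_V)_{\sigma\pi}>0$. By (7.1), $\mathrm{St}\circ t_V=\dim V\cdot\mathrm{St}$. So
$$\dim V\cdot\mathrm{St}_{\sigma\pi}\ \ge\ \mathrm{St}_{\sigma\sigma}\,(t_V)_{\sigma\pi}>0.$$
Since $\mathrm{St}\,\Theta_\pi$ is a finite combination, the set $\Pi$ is finite.

On the span of $\Pi$, the matrix of $\mathrm{St}$ is an idempotent with strictly positive entries. By Perron–Frobenius it has rank one. By (7.2) and self-adjointness it fixes $S_\Pi$. This proves (c).

**Step 5: $h$ is constant on each class.** Let $\pi\sim\sigma'$. Let $\Pi$ be the part of their class in the component of $\sigma'$. It is finite by Step 4.

For each $\sigma\in\Pi$, choose $V$ such that $\mathcal D_\sigma[h(\sigma)-h(\pi)]$ occurs in $T_V\mathcal D_\pi$. By Proposition 6.3, for large $n$ every $\mathcal D_{\sigma''}$ occurring up to shift in $L_n\mathcal D_\sigma$ satisfies $h(\sigma'')\ge h(\pi)$. Fix an $n$ that works for all $\sigma\in\Pi$.

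The functor $L_n$ is adjoint to the highest weight summand of $T_{V_{n\mu_0}^\vee}$. By (2.2), that summand is nonzero on $\mathcal D_{\sigma'}$. So $\mathcal D_{\sigma'}$ occurs up to shift in $L_n\mathcal D_\sigma$ for some $\sigma\in\Pi$.

Thus $h(\sigma')\ge h(\pi)$, and by symmetry equality holds. This proves (b). ∎

## 8. Proof of Theorems A and B

First suppose that the group has connected centre. It is then $G_b$ for a basic $b$ and a group $G$ as in §2.

A combination of discrete series characters is stable if and only if its restriction to the elliptic set is stable. This is Arthur's theorem [Ar96, Thm 6.1]; see [Va, §3.2] for groups that are not quasi-split. So Theorem 7.1(c) gives the basis $\{S_\Pi\}$ and the averaging formula. The partition is unique, because the $\Pi$ are the minimal supports of nonzero stable combinations. This proves Theorem A.

For Theorem B, let $b'$ be another basic class. Choose an irreducible $V$ such that $T_V$ carries the component of $b$ to that of $b'$. Since $T_V\mathcal D_\pi\ne0$, every equivalence class meets every component. This gives a bijection $\Pi\leftrightarrow\Pi'$.

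By (7.1), $t_VS_\Pi$ is $\epsilon(G_b)\epsilon(G_{b'})\dim V$ times the stable function on $G_{b'}(F)_{\rm ell}$ that matches $S_\Pi$. By Theorem 7.1(b), it is also a non-negative combination of the characters in $\Pi'$. Hence it is a positive multiple of $S_{\Pi'}$.

Every elliptic stable class occurs in both groups, and contains $|\mathfrak D_g|$ conjugacy classes in each. So matching stable functions have the same elliptic norm. This fixes the constant and proves Theorem B.

For a general $G$, choose a $z$-embedding $G\to G_z$ [Ka18, §5.1]. The group $G_z$ has connected centre and the same derived group as $G$, and
$$G_z(F)=G(F)\,Z(G_z)(F).$$
The same holds for the corresponding inner twists.

Fix a unitary central character of $G(F)$ and a unitary extension of it to $Z(G_z)(F)$. Restriction is then a bijection between the discrete series with these central characters. It respects characters, stable conjugacy and, up to a common factor, formal degrees. Stable combinations decompose according to central characters. So both theorems for $G$ follow from those for $G_z$. ∎
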